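# Gaussian and frozen fluctuations of unitary multi-matrix models at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study traces of polynomials in several $N\times N$ unitary matrices with joint density proportional to $\exp(N\operatorname{Tr}V)$. No smallness or convexity is assumed on $V$, so lattice Yang–Mills theory is included in every dimension and at every coupling. We prove that along the stationary Langevin dynamics, the increments of the traces are always asymptotically Gaussian given the master field, with a covariance computed from a free differential equation. If the traces have bounded variances, which we show to be the generic situation, their fluctuations are the sum of a non-degenerate Gaussian field and a conditionally independent field which is conserved by the dynamics. For generic potentials, the conserved field solves the linearized loop equations, and each of its components either vanishes or has Gaussian tails. Finally, in every model, a standardized trace is within $CN^{-c\min(\lambda,1)}$ of a Gaussian variable in total variation, where $\lambda$ is the spectral gap.

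## 1. Introduction

In [23], T. Lévy and M. Maïda proved a central limit theorem for the Brownian motion $U_N$ on the unitary group. If $f$ is a sufficiently regular real function on the unit circle, then $\operatorname{Tr}f(U_N(T))$, once centered, converges in distribution to a Gaussian variable. Its variance is the time integral of a quantity built from free unitary Brownian motions. As $T$ tends to infinity, it converges to the variance found by P. Diaconis and S. Evans [12] under the Haar measure. The result was extended to polynomials in several Brownian motions in [7, 11]. It thus describes the fluctuations of Wilson loops in Yang–Mills theory on the plane.

In dimension three or more, gauge theory is no longer built from independent matrices. One is led to measures of the form
$$\mu_N^V(dU)\ \propto\ e^{N\operatorname{Tr}V(U)}\prod_{e\in E}dU_e, \tag{1}$$
where $V$ is a linear combination of words in unitary matrices $U_e$ and their inverses. In this paper, we ask what becomes of the central limit theorem for an arbitrary measure of this form.

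It cannot survive unchanged. Already for one Hermitian matrix whose spectrum has several components, the limit is a Gaussian variable plus an independent discrete Gaussian variable, and it exists only along subsequences [4, 5, 26]. The discrete term records the number of eigenvalues in each component. The proofs rely on the joint density of the eigenvalues, which has no analogue for a general interaction between several matrices.

Our main result is that a decomposition of this kind holds for every model of the form (1) in which the variances stay bounded. The two terms are told apart by the Langevin dynamics, that is, the Brownian motion with the drift which makes $\mu_N^V$ reversible. Call *master field* any limit in distribution of the family of normalized traces.

- For every $V$, the increments of the traces along the dynamics are asymptotically Gaussian given the master field, which determines their covariance (Theorem 2.2).
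- If the traces under consideration have bounded variances, their fluctuations converge along subsequences to $G(t)+Z$. Given the master field, $G$ is a stationary Gaussian process and $Z$ is independent of $G$. The field $Z$ does not depend on time, and we call it the *frozen field* (Theorem 2.3).

Thus, in a model with a deterministic master field and bounded variances, only a conservation law can obstruct the central limit theorem. Two further results describe when this happens.

- For every model, the total variation distance between a standardized trace and a Gaussian variable is at most $CN^{-c\min(\lambda,1)}$, where $\lambda$ is the spectral gap. The constants do not depend on the number of matrices (Theorem 7.1). In particular, a Poincaré inequality alone implies the central limit theorem.
- After an arbitrarily small random perturbation of any polynomial potential, all variances are of order one. The frozen field then solves the linearized loop equations. Each of its components either vanishes or has Gaussian tails on both sides, as a discrete Gaussian variable does (Theorem 8.1).

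We do not prove that $Z$ is a discrete Gaussian field in general, nor that the master field is the same along all subsequences. We also do not establish new spectral gaps.

The large $N$ behaviour of interacting matrices has been studied mostly in two regimes. For small potentials, central limit theorems were proved by A. Guionnet and E. Maurel-Segala [15] in the Hermitian case and by A. Guionnet and J. Novak [17] in the unitary case, following [10]. They rest on inverting the linearized loop equations. For convex potentials, see [18, 20]. For lattice gauge theory at strong coupling, see the works of S. Chatterjee [9], of H. Shen, R. Zhu and X. Zhu [27], and of T. Lemoine [22]. Outside these regimes, there are results on confinement of the spectrum and on low temperature limits [13, 16], but we know of no general theorem on fluctuations. The equilibrium dynamical fluctuations of a single circular ensemble go back to H. Spohn [28].

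Our proof starts from the martingale method of T. Cabanal-Duvillard [6], in the form given in [23]. In the presence of a non-convex potential, the estimates on the brackets grow exponentially with time, so this method alone says nothing about equilibrium. We combine it with spectral estimates in the spirit of C. Kipnis and S. R. S. Varadhan [21], which are uniform in $N$ and require no mixing. Free diffusions with a drift were introduced by P. Biane and R. Speicher [3]. Theorem 7.1 is a relative of the second order Poincaré inequalities of [8]. The random perturbation of Section 8 is borrowed from spin glass theory [1, 14]. Generic potentials were used for multi-matrix models, at the level of the law of large numbers, by D. Jekel [19].

Section 2 introduces the dynamics and the covariance, and states the main theorems. Section 3 reduces them to a proposition on martingale brackets, which is proved in Sections 4 and 5. Section 6 shows that the Gaussian part never degenerates. Section 7 treats the spectral gap and lattice Yang–Mills theory, and Section 8 treats generic potentials.

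## 2. The Langevin dynamics of a unitary matrix model

### 2.1. Words and potentials

Let $E$ be a finite set. Let $\mathcal A$ be the complex group algebra of the free group on letters $(u_e)_{e\in E}$, with the involution $w^*=w^{-1}$. For a reduced word $w$, we write $|w|$ for its length and $n_e(w)$ for the number of occurrences of $u_e^{\pm1}$. Define linear maps by
$$\partial_e w=\sum_{w=au_eb}a\otimes u_eb-\sum_{w=au_e^{-1}b}au_e^{-1}\otimes b,\qquad D_e=m\circ\partial_e,\qquad m(a\otimes b)=ba .$$

An *observable* is a self-adjoint element $Q$ of $\mathcal A$. It is *trivial* if it is the sum of a scalar and of commutators. A *potential* is a formal series $V=\sum_{w\ne1}v_ww$ with $v_{w^{-1}}=\overline{v_w}$ and
$$\|V\|=\max_{e\in E}\sum_w|v_w|\,n_e(w)\,|w|^2<\infty .$$
For a translation invariant local interaction on a lattice, this norm does not grow with the volume.

The group $\mathsf G_N$ is either $\mathsf U(N)$, in which case we set $\alpha=0$, or $\mathsf{SU}(N)$, in which case $\alpha=1$. Its Lie algebra is $\mathfrak g_N$. We write $\operatorname{tr}=\frac1N\operatorname{Tr}$ and $\Pi A=A-\alpha\operatorname{tr}(A)I_N$. For a family of matrices $X=(X_e)_{e\in E}$, set
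$$\|X\|_p=\Big(\sum_e\operatorname{tr}|X_e|^p\Big)^{1/p}\quad(p=1,2),\qquad \|X\|_\infty=\max_e\|X_e\|_{\rm op}.$$
As in [23], the Riemannian metric on $\mathsf G_N^E$ is given by $\langle X,Y\rangle=N\sum_e\operatorname{Tr}(X_e^*Y_e)$. The corresponding norm is $|X|=N\|X\|_2$.

For $X\in\mathfrak g_N^E$, set $\mathcal L_Xf(U)=\frac{d}{dh}\big|_{h=0}f((e^{hX_e}U_e)_e)$, and extend this by complex linearity in $X$. Gradients are viewed as elements of $\mathfrak g_N^E$ through $\mathcal L_Xf=\langle\nabla f,X\rangle$. With the notation $(a\otimes b)\#X=aXb$, we have $\mathcal L_Xp=\sum_e\partial_ep\#X_e$ for $p\in\mathcal A$. Hence the function $F_Q(U)=\operatorname{Tr}Q(U)$ satisfies
$$\mathcal L_XF_Q=N\sum_e\operatorname{tr}(X_eD_eQ),\qquad \nabla F_Q=-\tfrac1N(\Pi D_eQ)_{e\in E}. \tag{2}$$
In particular, $|\nabla F_Q|$ is bounded independently of $N$.

Let $\mathcal T$ be the space of tracial states on $\mathcal A$, which is compact and metrizable for pointwise convergence. Each $U\in\mathsf G_N^E$ defines an element $\tau_U:p\mapsto\operatorname{tr}p(U)$ of $\mathcal T$. The *loop equations* for $\tau\in\mathcal T$ are
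$$S_{e,p}(\tau):=\tau\otimes\tau(\partial_ep)+\tau(pD_eV)-\alpha\,\tau(p)\tau(D_eV)=0,\qquad e\in E,\ p\in\mathcal A. \tag{3}$$

### 2.2. The stochastic differential equation

Let $\mu_N^V$ be the probability measure (1) on $\mathsf G_N^E$. The Langevin dynamics is the diffusion with generator
$$L=\tfrac12\Delta+\tfrac N2\langle\nabla \operatorname{Tr}V,\nabla\,\cdot\,\rangle .$$
We denote its semigroup by $(P_t)_{t\geq0}$. It is reversible for $\mu_N^V$, and $\mathbb E\langle\nabla f,\nabla g\rangle=-2\,\mathbb E[fLg]$ under this measure.

Let $B=(B_e)_{e\in E}$ be independent Brownian motions on $\mathsf G_N$ started at the identity, and set $b_e=-\frac12\Pi D_eV$. By Itô's formula, the diffusion can be constructed as
$$U_e(t)=A_e(t)B_e(t),\qquad \dot A_e(t)=b_e(U(t))A_e(t),\qquad A(0)=U(0). \tag{4}$$
Given $B$, this is an ordinary differential equation, and its solution is a $C^2$ function of $U(0)$. If $U(0)$ is moved in the direction $X(0)$, then $U(t)$ moves in the direction $X(t)$, where
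$$\dot X(t)=J(U(t))X(t),\qquad (J(U)X)_e=\mathcal L_Xb_e(U)+[b_e(U),X_e]. \tag{5}$$

### 2.3. The free Langevin dynamics

Equations (4) and (5) make sense in any $C^*$-algebra with a tracial state, which replaces $\operatorname{tr}$ in the definition of $\Pi$. They have unique solutions for every norm-continuous unitary path $B$. For (4), one uses the Picard iteration in which each step solves a linear equation whose coefficient is $b$ evaluated at the previous step. The iterates are unitary because $b_e^*=-b_e$, and $b$ is Lipschitz continuous on families of unitaries.

**Definition 2.1.** Let $V$ be a potential and let $\tau\in\mathcal T$. Consider a tracial $C^*$-probability space, whose trace we also denote by $\tau$, which contains unitaries $u=(u_e)$ with distribution $\tau$ and free unitary Brownian motions $(B_e)$ in the sense of [2]. We assume that the $B_e$ are mutually free and free from $u$. For observables $Q$ and $Q'$, let $(u(t),x(t))$ solve (4) and (5) with $u(0)=u$ and $x_e(0)=\Pi D_eQ'(u)$. We set
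$$\sigma_t(Q,Q')=-\sum_{e\in E}\tau\big(x_e(t)\,D_eQ(u(t))\big),\qquad t\ge0 .$$

This is a real bilinear form which depends only on $V$, $\tau$ and $t$. We write $\sigma_t^\tau$ when the dependence on $\tau$ matters. Whenever the integrand is non-negative, we set
$$\Sigma(Q)=\frac12\int_0^\infty\sigma_t(Q,Q)\,dt .$$

For example, take $V=0$, a single Haar unitary $u$, and $Q=\sum_j a_ju^j$. Then $\sigma_t(Q,Q)=\sum_j j^2|a_j|^2e^{-|j|t/2}$, and $\Sigma(Q)=\sum_j|j||a_j|^2$ is the variance of Diaconis and Evans.

### 2.4. Statement of the limit theorems

We fix $E$ and let $N$ tend to infinity along an infinite set of integers. We allow the potential to depend on $N$.

**(H)** *The potentials $V_N$ converge in norm to $V$. Under $\mu_N^{V_N}$, the state $\tau_U$ converges in distribution to a possibly random element $\tau$ of $\mathcal T$.*

Since $\mathcal T$ is compact, for a fixed potential every sequence of integers has a subsequence along which (H) holds. Let $(U(t))_{t\in\mathbb R}$ be the stationary Langevin dynamics of $\mu_N^{V_N}$, and set
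$$\xi_N(t,Q)=\operatorname{Tr}Q(U(t))-\mathbb E[\operatorname{Tr}Q(U(t))].$$
Convergence of processes indexed by $(t,Q)$ is meant in the sense of finite-dimensional distributions, jointly with $\tau_{U(0)}$.

**Theorem 2.2.** *Assume (H).*

1. *Almost surely, $\tau$ solves the loop equations, each $\sigma_t$ is symmetric and non-negative, $t\mapsto\sigma_t(Q,Q)$ is continuous and non-increasing, and $\sigma_0(Q,Q)>0$ for every non-trivial $Q$.*
2. *The process $\xi_N(t,Q)-\xi_N(0,Q)$ converges to a process $Y$ which, conditionally on $\tau$, is centered Gaussian with covariance*
$$\mathbb E[Y(s,Q)Y(t,Q')\mid\tau]=\frac12\Big(\int_0^{|s|}+\int_0^{|t|}-\int_0^{|t-s|}\Big)\sigma_r(Q,Q')\,dr .$$

**Theorem 2.3.** *Assume (H). Let $\mathcal Q$ be a real vector space of observables such that $\sup_N\operatorname{Var}(F_Q)<\infty$ for each $Q\in\mathcal Q$. Then almost surely $0<\Sigma(Q)<\infty$ for every non-trivial $Q\in\mathcal Q$. Moreover, every subsequence has a further subsequence along which*
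$$\big(\xi_N(t,Q)\big)_{t\in\mathbb R,\,Q\in\mathcal Q}\ \xrightarrow[N\to\infty]{(d)}\ \big(G(t,Q)+Z(Q)\big)_{t\in\mathbb R,\,Q\in\mathcal Q}.$$
*Here $Z$ is a centered random linear form on $\mathcal Q$. Conditionally on $(\tau,Z)$, the process $G$ is centered Gaussian with covariance*
$$\mathbb E[G(s,Q)G(t,Q')\mid\tau,Z]=\frac12\int_{|t-s|}^\infty\sigma_r(Q,Q')\,dr .$$
*In particular, if $\tau$ is deterministic, then $G$ and $Z$ are independent.*

The covariance of $G$ tends to $0$ as $|t-s|\to\infty$. Hence $Z$ is the long time average of the limiting process, and the decomposition is canonical.

## 3. Structure of the proof

Expectations of functions on $\mathsf G_N^E$ are taken under the Gibbs measure. The spectral theorem for $-L$ gives, for $f$ of class $C^1$ and $t,R>0$,
$$\mathbb E|f(U(t))-f(U(0))|^2\le t\,\mathbb E|\nabla f|^2, \tag{6}$$
$$\mathbb E|\nabla P_tf|^2\le\min\big(\mathbb E|\nabla f|^2,\ t^{-1}\mathbb E|f|^2\big), \tag{7}$$
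$$\mathbb E|P_{R+t}f-P_Rf|^2\le t^2R^{-1}\,\mathbb E|\nabla f|^2. \tag{8}$$
For instance, (8) follows from $e^{-2xR}(1-e^{-xt})^2\le xt^2/R$ for $x\ge0$. None of these inequalities involves a spectral gap.

To two observables we associate the functions
$$\Gamma_{s,t}^{Q,Q'}=\langle\nabla P_sF_Q,\nabla P_tF_{Q'}\rangle,\qquad s,t\ge0 .$$

**Proposition 3.1.** *Let $K$ be an upper bound for the norm of the potential.*

1. *There is a constant $C$, depending only on $Q$ and $Q'$, such that everywhere on $\mathsf G_N^E$,*
$$|\Gamma_{s,t}^{Q,Q'}|+N\,|\nabla\Gamma_{s,t}^{Q,Q'}|\le Ce^{4K(s+t)}.$$
2. *For fixed $s$ and $t$, one has $\mathbb E\big|\Gamma_{s,t}^{Q,Q'}-\Gamma_{s+t,0}^{Q,Q'}\big|^2=O(N^{-1})$.*
3. *The number $\sigma_t(Q,Q')$ depends continuously on $(V,\tau,t)$. If $V_N\to V$, then for every $t\geq0$,*
$$\sup_{U\in\mathsf G_N^E}\big|\Gamma_{t,0}^{Q,Q'}(U)-\sigma_t^{\tau_U}(Q,Q')\big|\longrightarrow0 .$$

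We first deduce the two theorems from this proposition.

*Proof of the first assertion of Theorem 2.2.* The loop equations follow from Lemma 4.1 below, and the strict positivity of $\sigma_0$ from Corollary 6.2.

By Proposition 3.1, $\Gamma_{s,t}^{Q,Q'}-\sigma_{s+t}^{\tau_U}(Q,Q')$ tends to $0$ in $L^2$. The symmetry and positivity of the scalar product therefore pass to the limit. By continuity and bilinearity, it suffices to consider countably many times and observables. Thus, almost surely, every $\sigma_t$ is symmetric and non-negative, and
$$2\sigma_{s+t}(Q,Q)\le\sigma_{2s}(Q,Q)+\sigma_{2t}(Q,Q).$$
Hence $t\mapsto\sigma_t(Q,Q)$ is convex. By (7), $\mathbb E[\sigma_{2t}(Q,Q)]=\lim_N\mathbb E|\nabla P_tF_Q|^2$ is bounded in $t$. By Fatou's lemma, this convex function almost surely does not tend to infinity, so it is non-increasing. $\square$

Fix observables $Q_1,\dots,Q_n$ and times $t_1,\dots,t_n$. By stationarity, we may assume that the times are non-negative. Set $Q=\sum_jQ_j$. For $R\geq1$, define
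$$Z_N^R(Q)=P_RF_Q(U(-R))-\mathbb E[F_Q],\qquad v_R(\tau)=\frac12\sum_{j,k}\int_{|t_j-t_k|}^{t_j+t_k+2R}\sigma_r^\tau(Q_j,Q_k)\,dr .$$

**Lemma 3.2.** *Assume (H). Almost surely $v_R(\tau)\ge0$. For every continuous function $\psi$ on $\mathcal T$, there is a constant $C$ independent of $R$ such that*
$$\limsup_{N}\Big|\mathbb E\Big[\psi(\tau_{U(0)})\,e^{i\sum_j\xi_N(t_j,Q_j)}\Big]-\mathbb E\Big[\big(\psi e^{-v_R/2}\big)(\tau_{U(-R)})\,e^{iZ_N^R(Q)}\Big]\Big|\le \frac C{\sqrt R}.$$

*Proof.* Let $(\mathcal F_r)$ be the filtration of the dynamics. For $r\ge-R$, consider the continuous martingale
$$M(r)=\sum_j\Big(\mathbb E[F_{Q_j}(U(t_j))\mid\mathcal F_r]-\mathbb E[F_{Q_j}(U(t_j))\mid\mathcal F_{-R}]\Big).$$
It is constant after time $\max_jt_j$. Denote its final value by $M$ and its final bracket by $\langle M\rangle$. By (8),
$$\sum_j\xi_N(t_j,Q_j)-M-Z_N^R(Q)=\sum_j(P_{R+t_j}-P_R)F_{Q_j}(U(-R))$$
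has $L^2$ norm at most $CR^{-1/2}$, uniformly in $N$.

Itô's formula gives
$$\langle M\rangle=\sum_{j,k}\int_{-R}^{t_j\wedge t_k}\Gamma^{Q_j,Q_k}_{t_j-r,\,t_k-r}(U(r))\,dr .$$
For fixed $R$, this is bounded uniformly in $N$. By Proposition 3.1 and dominated convergence, the integrand can be replaced by $\sigma^{\tau_{U(r)}}_{t_j+t_k-2r}(Q_j,Q_k)$, with an error which tends to $0$ in $L^1$. By (2) and (6), $\tau_{U(r)}(w)-\tau_{U(-R)}(w)$ tends to $0$ in $L^2$ for every word $w$. Since continuous functions on $\mathcal T$ are uniformly continuous, we obtain
$$\langle M\rangle-v_R(\tau_{U(-R)})\to0,\qquad \psi(\tau_{U(0)})-\psi(\tau_{U(-R)})\to0\qquad\text{in }L^1 .$$
In particular $v_R(\tau)\geq 0$ almost surely. Finally, $\mathbb E[e^{iM+\langle M\rangle/2}\mid\mathcal F_{-R}]=1$. Therefore $\mathbb E[e^{iM}\mid\mathcal F_{-R}]-e^{-v_R(\tau_{U(-R)})/2}$ tends to $0$ in $L^1$, and the result follows. $\square$

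*Proof of the second assertion of Theorem 2.2.* Linear combinations of increments correspond to the case $Q=0$, in which $Z_N^R(Q)=0$. By the first assertion and polarization, $\sigma_r$ converges almost surely to a bilinear form $\sigma_\infty$ as $r\to\infty$. Since $\sum_jQ_j=0$,
$$\sum_{j,k}\int_0^{t_j+t_k+2R}\sigma_r(Q_j,Q_k)\,dr=\sum_{j,k}\int_{2R}^{t_j+t_k+2R}\sigma_r(Q_j,Q_k)\,dr,$$
and the right-hand side tends to $\sum_{j,k}(t_j+t_k)\sigma_\infty(Q_j,Q_k)=0$. Hence $v_R(\tau)$ converges almost surely to
$$v=-\frac12\sum_{j,k}\int_0^{|t_j-t_k|}\sigma_r(Q_j,Q_k)\,dr\ \ge 0 .$$
Letting $R\to\infty$ in Lemma 3.2, we find that $\mathbb E[\psi(\tau_{U(0)})e^{i\sum_j\xi_N(t_j,Q_j)}]$ tends to $\mathbb E[\psi(\tau)e^{-v/2}]$. This is the stated convergence. $\square$

*Proof of Theorem 2.3.* For $Q\in\mathcal Q$, we have $\operatorname{Var}(F_Q)=\int_0^\infty\mathbb E[\Gamma^{Q,Q}_{s,s}]\,ds$. By Fatou's lemma,
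$$\mathbb E[\Sigma(Q)]\le\liminf_N\operatorname{Var}(F_Q)<\infty .$$
The space $\mathcal Q$ has a countable basis and the forms $\sigma_r$ are non-negative. Hence, almost surely, $r\mapsto\sigma_r(Q,Q')$ is integrable for all $Q,Q'\in\mathcal Q$. The positivity of $\Sigma(Q)$ follows from Theorem 2.2.

The variables $Z_N^R(Q)$ are centered, with variance at most $\operatorname{Var}(F_Q)$. By diagonal extraction, we find a subsequence of values of $N$ along which $(\tau_{U(-R)},Z_N^R)$ converges in distribution to a pair $(\tau,Z^R)$ for every integer $R\geq1$. Next, along a subsequence of values of $R$, the pair $(\tau,Z^R)$ converges in distribution to a pair $(\tau,Z)$. The variance bound shows that $Z$ is centered.

Take $Q_1,\dots,Q_n\in\mathcal Q$. Then $v_R(\tau)$ converges almost surely to
$$v_\infty=\frac12\sum_{j,k}\int_{|t_j-t_k|}^\infty\sigma_r(Q_j,Q_k)\,dr\ \geq0.$$
The distribution of $\tau$ is the same in all the pairs $(\tau,Z^R)$, and the continuous functions $\psi e^{-v_R/2}$ converge to $\psi e^{-v_\infty/2}$ in $L^1$ of this distribution. We can therefore let $R\to\infty$ in Lemma 3.2, and we obtain
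$$\lim_N\mathbb E\Big[\psi(\tau_{U(0)})e^{i\sum_j\xi_N(t_j,Q_j)}\Big]=\mathbb E\Big[\psi(\tau)\,e^{i\sum_jZ(Q_j)}\,e^{-v_\infty/2}\Big].$$
This identifies the limit as $G+Z$. $\square$

## 4. Regularity of the generator and of the semigroup

In this section, $\|V\|\le K$. No constant depends on $N$ or on the set $E$.

### 4.1. Divergences

For $e\in E$ and $p\in\mathcal A$, let $Y_{e,p}$ be the complex vector field whose component at $e$ is $\frac1N\Pi p(U)$ and whose other components vanish. Let $\delta_{e,p}$ be its divergence with respect to $\mu_N^V$, so that
$$\mathbb E[\delta_{e,p}\,f]=-\mathbb E[\mathcal L_{Y_{e,p}}f]. \tag{9}$$

**Lemma 4.1.** *One has*
$$\delta_{e,p}=N\,S_{e,p}(\tau_U)-\tfrac\alpha N\,\tau_U(D_ep). \tag{10}$$
*Moreover, $\mathbb E|\delta_{e,p}|^2\le C(K,p)$ and $\mathbb E|P_R\delta_{e,p}|^2\le C(p)/R$. Consequently, $\mathbb E|S_{e,p}(\tau_U)|^2\le C(K,p)N^{-2}$ and $\mathbb E|LF_Q|^2\le C(K,Q)$.*

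*Proof.* Let $(X_a)$ be an orthonormal basis of the copy of $\mathfrak g_N$ indexed by $e$. The coordinates of $Y_{e,p}$ are $-\operatorname{Tr}(X_ap)$. Therefore
$$\delta_{e,p}=-\sum_a\operatorname{Tr}\big(X_a\,\partial_ep\#X_a\big)+\operatorname{Tr}(\Pi p\cdot D_eV).$$
The classical identity $\sum_aX_aAX_a=-\operatorname{tr}(A)I_N+\alpha N^{-2}A$ gives (10).

Now take $f=\overline{\delta_{e,p}}$ in (9). By (10), $f/N$ is a sum of products of at most two normalized traces of words. For any word $w$,
$$|\mathcal L_{Y_{e,p}}\operatorname{tr}w|\le n_e(w)\|Y_{e,p}\|_\infty\le C(p)\,n_e(w)/N .$$
Since $\sum_w|v_w|n_e(w)^2\le K$, we get $\mathbb E|\delta_{e,p}|^2\le C(K,p)$.

The norm $|Y_{e,p}|$ is bounded by $C(p)$. By reversibility, (9) and (7), every smooth function $g$ satisfies
$$|\mathbb E[g\,P_R\delta_{e,p}]|=|\mathbb E[\mathcal L_{Y_{e,p}}P_Rg]|\le C(p)R^{-1/2}(\mathbb E|g|^2)^{1/2}.$$
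This proves the second bound. Finally, $2LF_Q$ is the divergence of $\nabla F_Q$, which equals $-\sum_e\delta_{e,D_eQ}$ by (2). The sum runs only over the letters of $Q$. $\square$

### 4.2. First and second derivatives

**Lemma 4.2.** *There is a constant $C$ depending only on $Q$ such that, for all $X,Y\in\mathfrak g_N^E$,*
$$|\mathcal L_XP_tF_Q|\le CNe^{2Kt}\min(\|X\|_1,\|X\|_2),\qquad |\mathcal L_Y\mathcal L_XP_tF_Q|\le CNe^{4Kt}\|Y\|_2\|X\|_\infty .$$

*Proof.* Words are unitary, and $\Pi$ has norm at most $2$ for each of the norms $\|\cdot\|_p$, $p\in\{1,2,\infty\}$. Hence
$$\|(J(U)X)_e\|_p\le\sum_f\Big(\sum_w|v_w|n_e(w)n_f(w)\Big)\|X_f\|_p+\Big(\sum_w|v_w|n_e(w)\Big)\|X_e\|_p .$$
A symmetric matrix with non-negative entries and row sums at most $K$ has norm at most $K$ on each $\ell^p(E)$. It follows that
$$\|J(U)X\|_p\le2K\|X\|_p. \tag{11}$$
Differentiating $J(U)$ in the direction $Y$ inserts one factor $Y_f$ into each word. We estimate this factor in $L^2$ norm and the factor coming from $X$ in operator norm. This gives
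$$\|((\mathcal L_YJ)X)_e\|_2\le2\|X\|_\infty\sum_f\Big(\sum_w|v_w|\,|w|\,n_e(w)n_f(w)\Big)\|Y_f\|_2 ,$$
and therefore
$$\|(\mathcal L_YJ)X\|_2\le2K\|Y\|_2\|X\|_\infty. \tag{12}$$

Let $X(t)$ and $Y(t)$ be the solutions of (5) started at $X$ and $Y$. By (11), $\|X(t)\|_p\le e^{2Kt}\|X\|_p$, and similarly for $Y$. By (2),
$$\mathcal L_XP_tF_Q(U)=N\,\mathbb E_B\sum_e\operatorname{tr}\big(X_e(t)D_eQ(U(t))\big), \tag{13}$$
where $U(0)=U$ and $\mathbb E_B$ is the expectation over $B$. The first inequality follows.

Let $X'(t)$ be the derivative of $X(t)$ when $U(0)$ moves in the direction $Y$. It satisfies $X'(0)=0$ and $\dot X'=JX'+(\mathcal L_{Y(t)}J)X(t)$. By (11), (12) and Gronwall's lemma,
$$\|X'(t)\|_2\le e^{4Kt}\|Y\|_2\|X\|_\infty .$$
The derivative of (13) in the direction $Y$ is
$$N\,\mathbb E_B\sum_e\operatorname{tr}\Big(X'_e(t)\,D_eQ(U(t))+X_e(t)\,(\mathcal L_{Y(t)}D_eQ)(U(t))\Big).$$
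Only the letters of $Q$ contribute to the sum, and the second inequality follows. $\square$

## 5. Convergence of the bracket

### 5.1. The bracket varies slowly

*Proof of the first assertion of Proposition 3.1.* Recall that $\mathcal L_Xf=N^2\sum_e\operatorname{tr}((\nabla f)_e^*X_e)$. By duality, the first inequality of Lemma 4.2 gives
$$|\nabla P_tF_Q|\le Ce^{2Kt},\qquad\|\nabla P_tF_Q\|_\infty\le CN^{-1}e^{2Kt}.$$
For the second estimate, one tests against $X_e=\Pi(i\pi)$, where $\pi$ is a rank one orthogonal projection. The first estimate bounds $\Gamma^{Q,Q'}_{s,t}$.

Set $f=P_sF_Q$ and $g=P_tF_{Q'}$. At a point $U$,
$$\mathcal L_Y\langle\nabla f,\nabla g\rangle=(\mathcal L_Y\mathcal L_Xf)\big|_{X=\nabla g(U)}+(\mathcal L_Y\mathcal L_Xg)\big|_{X=\nabla f(U)} .$$
By Lemma 4.2, the modulus of this expression is at most $Ce^{4K(s+t)}\|Y\|_2=Ce^{4K(s+t)}|Y|/N$. $\square$

### 5.2. The bracket depends only on the total time

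*Proof of the second assertion of Proposition 3.1.* Set $\Phi=\Gamma^{Q,Q'}_{s+t,0}-\Gamma^{Q,Q'}_{s,t}$. For $0\le r\le t$, set $f_r=P_{s+r}F_Q$ and $g_r=P_{t-r}F_{Q'}$. Then
$$\Phi=\int_0^t\big(\langle\nabla Lf_r,\nabla g_r\rangle-\langle\nabla f_r,\nabla Lg_r\rangle\big)\,dr .$$
We multiply by $\Phi$ and integrate by parts. For the first term,
$$\mathbb E[\Phi\langle\nabla Lf_r,\nabla g_r\rangle]=-2\,\mathbb E[\Phi\,Lf_r\,Lg_r]-\mathbb E[Lf_r\langle\nabla\Phi,\nabla g_r\rangle].$$
The term $\mathbb E[\Phi\,Lf_r\,Lg_r]$ is symmetric in $f_r$ and $g_r$, so it cancels. We are left with
$$\mathbb E[\Phi^2]=\int_0^t\mathbb E\big[Lg_r\langle\nabla\Phi,\nabla f_r\rangle-Lf_r\langle\nabla\Phi,\nabla g_r\rangle\big]\,dr .$$
Since $L$ commutes with the semigroup, Lemma 4.1 shows that $Lf_r$ and $Lg_r$ are bounded in $L^2$. The gradients of $f_r$ and $g_r$ are bounded, and $|\nabla\Phi|=O(N^{-1})$ by the first assertion. $\square$

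### 5.3. Identification of the limit

We use the following form of the theorems of P. Biane [2] and D. Voiculescu [29]. Let $U_N\in\mathsf G_N^E$ be deterministic, with $\tau_{U_N}\to\tau$. Then the normalized trace of any word in $U_N$ and in finitely many values of $B$ converges in probability to the corresponding trace in the space of Definition 2.1. The case of $\mathsf{SU}(N)$ follows from that of $\mathsf U(N)$, because the two Brownian motions differ by a scalar phase which tends to $1$ (see [23, Section 7]).

*Proof of the third assertion of Proposition 3.1.* By (2) and (13),
$$\Gamma^{Q,Q'}_{t,0}(U)=\mathbb E_B[H],\qquad H=-\sum_e\operatorname{tr}\big(X_e(t)D_eQ(U(t))\big),\qquad X_e(0)=\Pi D_eQ'(U).$$
The same expression $H$, evaluated in the free model, is $\sigma_t(Q,Q')$. We approximate it by trace polynomials, uniformly over the underlying algebra.

Fix $h>0$. On each interval $[jh,(j+1)h]$, replace the argument $U(t)$ of $b$ and $J$ in (4) and (5) by $A^h(jh)B(jh)$. This defines approximate solutions $A^h,X^h$ and an approximation $H^h$ of $H$. The $A_e^h$ are unitary, and $X^h$ satisfies the same norm bounds as $X$. Replacing the letters of a word one at a time, we find that for unitary families $U$ and $U'$,
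$$\|b(U)-b(U')\|_2\le C\|U-U'\|_2,\qquad\|(J(U)-J(U'))X\|_2\le C\|U-U'\|_2\|X\|_\infty .$$
Gronwall's lemma now gives
$$|H-H^h|\le C\Big(h+\int_0^t\|B(s)-B(h\lfloor s/h\rfloor)\|_2\,ds\Big).$$
The right-hand side has expectation $O(\sqrt h)$ uniformly in $N$, and it is $O(\sqrt h)$ in the free model. The constants are uniform for bounded $t$ and $\|V\|$.

For fixed $h$, the quantity $H^h$ is obtained from finitely many exponentials of bounded elements and bounded linear maps. We may truncate the series $V$, and then the exponential series. This shows that $H^h$ is a limit of polynomials in the normalized traces of words in $U$, the $B(jh)$ and $B(t)$. The limit is uniform over all unitary inputs and over $V$ in a compact set, and the coefficients of the polynomials are continuous in $V$.

It follows that $\sigma_t$ is continuous in $(V,\tau)$. Continuity in $t$ holds uniformly in $\tau$ and in bounded $V$, by (4), (5) and the continuity of $B$. It also follows that $\Gamma^{Q,Q'}_{t,0}(U_N)\to\sigma_t^\tau(Q,Q')$ whenever $V_N\to V$ and $\tau_{U_N}\to\tau$. The uniform convergence is then a consequence of the compactness of $\mathcal T$. $\square$

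## 6. Non-degeneracy of the covariance

The next lemma is a unitary version of an argument of T. Mai, R. Speicher and M. Weber [24].

**Lemma 6.1.** *Suppose that $\tau\in\mathcal T$ satisfies*
$$|\tau\otimes\tau(\partial_ep)|\le K\,\tau(p^*p)^{1/2}\qquad\text{for all }e\in E,\ p\in\mathcal A. \tag{14}$$
*Then $\tau(p^*p)>0$ for every non-zero $p\in\mathcal A$.*

*Proof.* The set $\mathcal N=\{p:\tau(p^*p)=0\}$ is a two-sided ideal. Let $\mathcal B=\mathcal A/\mathcal N$. For $p\in\mathcal N$ and $a,b\in\mathcal A$, the Leibniz rule and (14) give
$$\tau\otimes\tau\big((a\otimes1)\,\partial_ep\,(1\otimes b)\big)=\tau\otimes\tau(\partial_e(apb))=0 .$$
The forms $\tau(a\,\cdot)$ separate the points of $\mathcal B$. Hence $\partial_ep=0$ in $\mathcal B\otimes\mathcal B$.

For a letter $y\in\{u_e,u_e^{-1}\}$, define
$$\partial'_yw=\sum_{w=ayb}a\otimes b-\sum_{w=ay^{-1}b}ay^{-1}\otimes y^{-1}b .$$
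We have $\partial'_{u_e}p=(1\otimes u_e^{-1})\,\partial_ep$ and $\partial'_{u_e^{-1}}p=-\partial_ep\,(u_e\otimes1)$. So $\partial'_yp=0$ in $\mathcal B\otimes\mathcal B$ for all $p\in\mathcal N$.

Suppose that $\mathcal N\ne0$. Let $p$ be a non-zero element of $\mathcal N$ of minimal degree $n$, so that $n\ge1$.

If $n=1$, then for some $y$ we get $c\,1\otimes1=c'\,y^{-1}\otimes y^{-1}$ with $c\ne0$. Hence $y$ equals a scalar $z$ in $\mathcal B$. But $\partial'_y(y-z)=1\otimes1\neq0$, a contradiction.

If $n\ge2$, let $xy$ be a reduced word of length $n$ which occurs in $p$, with last letter $y$. The words of length less than $n$ are linearly independent in $\mathcal B$. Choose linear forms $\varphi$ and $\chi$ on $\mathcal B$ which, on these words, are the indicator functions of $x$ and of $1$ respectively. We apply $\varphi\otimes\chi$ to $\partial'_yp$.

The terms from the first sum give the coefficient of $xy$ in $p$. A term from the second sum can contribute only if $y^{-1}b$ has length $n$. In that case $a=1$, and $\varphi(y^{-1})=0$ because $x\ne y^{-1}$. Thus the coefficient of $xy$ vanishes, a contradiction. $\square$

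**Corollary 6.2.** *Let $Q$ be a non-trivial observable. If $\tau$ satisfies (14), then $\sum_e\tau(|\Pi D_eQ|^2)>0$. In particular, $\sigma_0(Q,Q)>0$ for every solution of the loop equations.*

*Proof.* The element $D_ew$ depends only on the conjugacy class of $w$ and is supported on this class. Suppose that $w$ is cyclically reduced and $n_e(w)>0$. Then $D_ew\ne0$, because no rotation of $w$ both starts with $u_e$ and ends with $u_e^{-1}$. Hence some $D_eQ$ is non-zero and has no constant term, and Lemma 6.1 applies to $\Pi D_eQ$. Finally, (3) implies (14) with $K=\|V\|$. $\square$

**Proposition 6.3.** *Let $Q$ be a non-trivial observable and let $K>0$. There are $c>0$ and $N_0$ such that $\operatorname{Var}(F_Q)\ge c$ under $\mu_N^V$ for all $N\ge N_0$, all finite sets $E$ containing the letters of $Q$, and all $V$ with $\|V\|\le K$.*

*Proof.* Integration by parts and the Cauchy–Schwarz inequality give
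$$(\mathbb E|\nabla F_Q|^2)^2\le4\operatorname{Var}(F_Q)\,\mathbb E|LF_Q|^2.$$
By Lemma 4.1, it suffices to bound $\mathbb E|\nabla F_Q|^2$ from below.

Suppose that it tends to $0$ along a sequence of models with $N\to\infty$. Let $E_0$ be the set of letters of $Q$. By Lemma 4.1 and a diagonal argument, there are configurations $U_N$ such that $|\nabla F_Q|(U_N)\to0$ and $S_{e,p}(\tau_{U_N})\to0$ for all $e\in E_0$ and all polynomials $p$ in the letters of $E_0$. Let $\tau$ be a limit point of the restrictions of $\tau_{U_N}$ to these polynomials. Since $\|D_eV\|_{\rm op}\le K$, the state $\tau$ satisfies (14). It also satisfies $\sum_e\tau(|\Pi D_eQ|^2)=0$, which contradicts Corollary 6.2. $\square$

This completes the proofs of Theorems 2.2 and 2.3.

## 7. The spectral gap and lattice Yang–Mills theory

Let $\lambda$ be the spectral gap of $-2L$, that is, the largest constant such that $\lambda\operatorname{Var}(f)\le\mathbb E|\nabla f|^2$ under $\mu_N^V$ for all smooth $f$.

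**Theorem 7.1.** *Let $Q$ be a non-trivial observable and let $K>0$. There are constants $C$ and $N_0$, depending only on $Q$ and $K$, with the following property. For every finite set $E$ containing the letters of $Q$, every potential with $\|V\|\le K$ and every $N\ge N_0$,*
$$d_{\rm TV}\left(\frac{F_Q-\mathbb E[F_Q]}{\sqrt{\operatorname{Var}(F_Q)}},\ \mathcal N(0,1)\right)\le C\,N^{-\frac{\min(\lambda,1)}{16K+4}} .$$

Thus the central limit theorem holds as soon as $\lambda\log N\to\infty$.

*Proof.* Set $s^2=\operatorname{Var}(F_Q)$ and $W=(F_Q-\mathbb E[F_Q])/s$. By Stein's method [25, Section 3.3], the distance to be estimated is at most the supremum of $|\mathbb E[\varphi'(W)-W\varphi(W)]|$ over functions $\varphi$ of class $C^1$ with $|\varphi|\le2$ and $|\varphi'|\le2$.

For $T>0$, set $\Theta=\frac12\int_0^T\Gamma^{Q,Q}_{t,0}\,dt$. Since $W-P_TW=-\int_0^TLP_tW\,dt$, integration by parts gives
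$$\mathbb E[(W-P_TW)\varphi(W)]=s^{-2}\,\mathbb E[\Theta\,\varphi'(W)].$$
We have $\mathbb E|P_TW|^2\le e^{-\lambda T}$. Taking $\varphi(x)=x$ in the last identity shows that $|1-s^{-2}\mathbb E[\Theta]|\le e^{-\lambda T/2}$. Hence the distance is at most
$$2s^{-2}\sqrt{\operatorname{Var}(\Theta)}+4e^{-\lambda T/2}.$$
By the Poincaré inequality and the first assertion of Proposition 3.1,
$$\sqrt{\operatorname{Var}(\Theta)}\le C\lambda^{-1/2}N^{-1}e^{(4K+1)T}.$$
By Proposition 6.3, $s^2$ is bounded below. With $T=\log N/(8K+2)$, we obtain the bound
$$C(\lambda N)^{-1/2}+4N^{-\lambda/(16K+4)}.$$
If $\lambda\ge1/\log N$, the first term is $O(N^{-1/4})$ and the result follows. If $\lambda<1/\log N$, the stated inequality holds trivially for $C\ge e$. $\square$

As an illustration, consider $\mathsf{SU}(N)$ lattice Yang–Mills theory on a discrete torus of dimension $d\ge2$. Here $E$ is the set of positively oriented edges, and $V=\frac\beta2\sum_p(p+p^{-1})$, where $p$ runs over the boundary words of the plaquettes. For side length at least $3$, we have $\|V\|=32(d-1)|\beta|$.

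Assume that $|\beta|<\frac1{16(d-1)}$. Shen, Zhu and Zhu [27] verified the Bakry–Émery criterion for these measures. In our normalization, it gives $\lambda\ge\frac12-8(d-1)|\beta|$. They also proved that, for fixed $N$, the measures converge to a measure on the edges of $\mathbb Z^d$ as the side length tends to infinity.

**Corollary 7.2.** *Assume that $|\beta|<\frac1{16(d-1)}$. Consider any non-trivial real linear combination of real and imaginary parts of Wilson loops, under the infinite volume measure. For large $N$, its variance lies between two positive constants. Once standardized, it is within $CN^{-\gamma}$ of $\mathcal N(0,1)$ in total variation, where $\gamma>0$ depends only on $d$ and $\beta$.*

*Proof.* The Poincaré inequality, Proposition 6.3 and Theorem 7.1 give these bounds uniformly in the volume. For fixed $N$, the mean and the variance converge with the volume, and the total variation distance is lower semicontinuous under weak convergence. $\square$

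## 8. Behaviour of the frozen field for generic potentials

### 8.1. Statement of the result

The bounded variance hypothesis of Theorem 2.3 is rarely restrictive. Indeed, under $\mu_N^{V+\beta Q}$,
$$\frac d{d\beta}\,\mathbb E[\operatorname{tr}Q]=\operatorname{Var}(F_Q),\qquad\text{so that}\qquad\int_{\mathbb R}\operatorname{Var}(F_Q)\,d\beta\le2\sup|\operatorname{tr}Q|. \tag{15}$$
By Fatou's lemma, for almost every $\beta$ the variance of $F_Q$ is bounded along a subsequence. For instance, Theorem 2.3 applies along such a subsequence to the Wilson action itself, on any finite lattice, at almost every coupling.

To control all words at once, we perturb all the coefficients. Let $V_0$ be a potential with finitely many terms, and let $\varepsilon>0$. Set $k=|E|$, $\theta=(4k)^{-3}$ and $\rho=(4k)^2$. Let $\mathcal W$ contain one word from each pair $\{w,w^{-1}\}$ with $w\ne1$. Define
$$V^\beta=V_0+\varepsilon\sum_{w\in\mathcal W}\theta^{|w|}\big(\beta_w\operatorname{Re}w+\beta'_w\operatorname{Im}w\big),$$
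where the coordinates of $\beta=(\beta_w,\beta_w')_{w\in\mathcal W}$ are independent and uniform on $[0,1]$. Then $\|V^\beta-V_0\|=O(\varepsilon)$. We write $\mathbf E$ for the expectation over $\beta$.

Let $\tau$ solve the loop equations of $V^\beta$. A *zero mode* at $\tau$ is a tracial linear form $z$ on $\mathcal A$ such that $z(1)=0$, $\sup_w\rho^{-|w|}|z(w)|<\infty$, and $z(\Xi_{e,p})=0$ for all $e$ and $p$, where
$$\Xi_{e,p}=({\rm id}\otimes\tau+\tau\otimes{\rm id})(\partial_ep)+p\,D_eV^\beta-\alpha\big(\tau(p)D_eV^\beta+\tau(D_eV^\beta)\,p\big).$$
These conditions are the linearization of (3) at $\tau$. There are at most $(2k)^m$ words of length $m$, and $2k\theta\rho=\frac12$. Hence $\Xi_{e,p}$ is a series $\sum c_ww$ with $\sum|c_w|\rho^{|w|}<\infty$, and $z(\Xi_{e,p})$ is well defined.

Fix a non-trivial observable $Q$. Under $\mu_N^{V^\beta}$, let $\bar\tau_N=\mathbb E[\tau_U]$, and let $\nu_N$ be the distribution of $F_Q-\mathbb E[F_Q]$. Both are functions of the random parameter $\beta$.

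**Theorem 8.1.** *For every $N$ and every word $w$,*
$$\mathbf E\big[\operatorname{Var}(\operatorname{Tr}w)\big]\le4\,\varepsilon^{-1}\theta^{-|w|}. \tag{16}$$
*The triples $(\beta,\bar\tau_N,\nu_N)$ form a tight sequence. Let $(\beta,\tau,\nu)$ be any of its limit points in distribution. Then almost surely, $\tau$ solves the loop equations of $V^\beta$, the number $\Sigma(Q)$ computed from $(V^\beta,\tau)$ belongs to $(0,\infty)$, and*
$$\nu=\mathcal N(0,\Sigma(Q))*\zeta,$$
*where the probability measure $\zeta$ satisfies one of the following two conditions.*

1. *It is the Dirac mass at $0$.*
2. *There is $\kappa\in(0,\infty)$ such that, as $x\to+\infty$,*
$$\log\zeta([x,\infty))\sim\log\zeta((-\infty,-x])\sim-\frac{x^2}{2\kappa},$$
*and there is a zero mode $z$ at $\tau$ with $z(Q)\ne0$.*

So, for generic potentials, the central limit theorem holds whenever the linearized loop equations have no non-zero solution. No bound on their inverse is needed.

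### 8.2. Tightness

Applying (15) to $\operatorname{Re}w$ and $\operatorname{Im}w$ gives (16). The same argument proves (16) when $\beta$ is translated by any deterministic vector with finite support.

Let $\Lambda_N^\beta(s)=\log\int e^{sx}\,\nu_N(dx)$, which is non-negative. There is a vector $h$ with finite support such that $V^\beta+\frac sNQ=V^{\beta+sh/N}$, up to a scalar. Consequently,
$$(\Lambda_N^\beta)''(s+r)=(\Lambda_N^{\beta+sh/N})''(r), \tag{17}$$
and $(\Lambda_N^\beta)''(s)$ is the variance of $F_Q$ at the parameter $\beta+sh/N$. It follows that $\mathbf E[(\Lambda_N^\beta)''(s)]\le C$ and $\mathbf E[\Lambda_N^\beta(s)]\le Cs^2$, uniformly in $N$ and $s$. Since $2k\rho^{-2}\theta^{-1}=\frac12$, the variable
$$W_N=\sum_w\rho^{-2|w|}\operatorname{Var}(\operatorname{Tr}w)+\sum_{m\ge1}m^{-4}\big(\Lambda^\beta_N(m)+\Lambda^\beta_N(-m)\big)$$
has bounded expectation. This proves tightness.

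Given a limit point, we refine the subsequence so that $(\beta,\bar\tau_N,\nu_N,W_N)$ converges in distribution. By Skorokhod's theorem, we may realize this convergence almost surely, with parameters $\beta^{(N)}\to\beta$.

For almost every realization, the potentials $V^{\beta^{(N)}}$ converge in norm and $W_N$ is bounded. Hence (H) holds with the deterministic master field $\tau$, and Theorem 2.3 applies to the space of all observables. It gives $0<\Sigma(Q)<\infty$ and $\nu=\mathcal N(0,\Sigma(Q))*\zeta$, where $\zeta$ is the distribution of $Z(Q)$. Moreover, all exponential moments of $\nu_N$ are bounded. The functions $\Lambda_N$ therefore converge, with their derivatives, to the logarithmic Laplace transform $\Lambda$ of $\nu$.

### 8.3. The frozen field is a zero mode

We work with a fixed realization as above. We extend $\xi_N=\xi_N(0,\cdot)$, $Z_N^R$ and $Z$ to $\mathcal A$ by complex linearity. They are tracial and vanish at $1$. By Fatou's lemma,
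$$\sum_w\rho^{-2|w|}\,\mathbb E|Z(w)|^2\le\sup_NW_N<\infty .$$
So $Z$ almost surely satisfies the growth condition in the definition of a zero mode.

The function $S_{e,p}$ is a polynomial of degree two in the state, and $\tau_U=\bar\tau_N+\xi_N/N$. By (10),
$$\delta_{e,p}=NS_{e,p}(\bar\tau_N)+\xi_N(\Xi^N_{e,p})+O(N^{-1})\qquad\text{in }L^1,$$
where $\Xi^N_{e,p}$ is defined from $(\beta^{(N)},\bar\tau_N)$. Both $\delta_{e,p}$ and $\xi_N$ are centered, so $NS_{e,p}(\bar\tau_N)=O(N^{-1})$. Also, $\Xi^N_{e,p}$ converges to $\Xi_{e,p}$ for the norm $\sum|c_w|\rho^{|w|}$, and $\mathbb E|\xi_N(w)|^2\le W_N\rho^{2|w|}$. Hence $\delta_{e,p}-\xi_N(\Xi_{e,p})$ tends to $0$ in $L^1$.

We now apply $P_R$, which is a contraction of $L^1$. By Lemma 4.1,
$$\limsup_N\ \mathbb E|Z_N^R(\Xi_{e,p})|\le CR^{-1/2}.$$
The contribution of long words to $Z_N^R(\Xi_{e,p})$ is small in $L^2$, uniformly in $N$ and $R$. We can thus let $N$ and then $R$ tend to infinity, as in the construction of $Z$, and we obtain $Z(\Xi_{e,p})=0$ almost surely. It suffices to consider countably many $p$, so $Z$ is almost surely a zero mode. If $\zeta$ is not the Dirac mass at $0$, some zero mode therefore satisfies $z(Q)\ne0$.

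### 8.4. The tails of the frozen field

Fix $s\in\mathbb R$. The distributions of $\beta$ and of $\beta+sh/N$ are at distance $O(N^{-1})$ in total variation. The derivative with respect to $s$ of $\bar\tau_N(w)$, evaluated at $\beta+sh/N$, is $N^{-1}\operatorname{Cov}(\operatorname{Tr}w,F_Q)$. By the translated form of (16), this shift changes $\bar\tau_N(w)$ by $O(N^{-1})$ in mean. Passing to the limit in (17), we find that
$$\big(\beta,\tau,(\Lambda''(s+r))_{r\in\mathbb R}\big)\quad\text{and}\quad\big(\beta,\tau,(\Lambda''(r))_{r\in\mathbb R}\big)$$
have the same distribution.

The logarithmic Laplace transform of $\zeta$ is $\Lambda_\zeta(s)=\Lambda(s)-\frac12\Sigma(Q)s^2$, and $\Sigma(Q)$ is a measurable function of $(\beta,\tau)$. Hence $\Lambda_\zeta''$ is a stationary process. It is continuous and non-negative, and it is integrable by Fatou's lemma. Let $\kappa$ be the conditional expectation of $\Lambda_\zeta''(0)$ given the invariant $\sigma$-field of this process. By Birkhoff's theorem, almost surely,
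$$\frac1s\int_0^s\Lambda_\zeta''(r)\,dr\longrightarrow\kappa\qquad\text{as }s\to\pm\infty .$$

On the invariant event $\{\kappa=0\}$, we have $\Lambda''_\zeta(0)=0$ almost surely. Since $\zeta$ is centered, it is then the Dirac mass at $0$.

On the event $\{\kappa>0\}$, we have $x^{-2}\Lambda_\zeta(xs)\to\kappa s^2/2$ for every real $s$ as $x\to\infty$. The Gärtner–Ellis theorem, applied to $Z(Q)/x$ at speed $x^2$, gives the stated asymptotics for both tails. In particular $\zeta$ is not a Dirac mass, and Section 8.3 provides a zero mode which does not vanish on $Q$. This completes the proof of Theorem 8.1. $\square$
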